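\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bo}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\Var}{{\rm Var}}
\newcommand{\head}[1]{\par\smallskip\noindent{\bf #1}}

\begin{document}
\title{Phase separation for tilted surfaces: \\
logarithmic roughness at a free edge \\ and curvature of the solid-on-solid crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two results on tilted integer-valued random surfaces over $\Z^2$. Each holds at every temperature. First, along the free edge of a cylinder, the mean-square fluctuation of the height is at least an absolute constant times the logarithm of the circumference. This is true for every convex nearest-neighbour potential and every non-integer slope, and at non-zero integer slopes as well for the solid-on-solid model with a diagonal edge. Second, the solid-on-solid surface tension satisfies $\det D^2\sigma(\bo u)\le\pi^2(1+|u_1|+|u_2|)^{-4}$ away from $\bo u=\bo 0$, in the sense of Monge--Amp\`ere measures. The right-hand side is the exact value at zero temperature. It follows that the rounded part of the crystal has projected area at most $2\pi^2/3$, carries no facet, and leaves the horizontal facet at least as fast as the Pokrovsky--Talapov law predicts.
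\end{abstract}

\section{Introduction}

Two questions are asked of the boundary between coexisting phases: what is its macroscopic shape, and how far does it fluctuate? In the plane, both have precise answers. For the subcritical random cluster model, the Wulff curve is analytic and strictly convex \cite{civ}. Starting from this fact, Hammond \cite{ham3} proved by surgery that the droplet boundary is regular down to a logarithmic scale, a result on which the fluctuation bounds of \cite{ham12} rest.

In three dimensions the boundary is a surface, and the lattice may pin it. A horizontal surface is rigid at low temperature, and gives rise to a facet of the crystal. A tilted one is expected to have logarithmic variance at every temperature, and to belong to a curved part of the crystal; see \cite{velenik,ll1}. The aim of this paper is to prove quantitative statements of both kinds for effective models of the surface. No restriction is placed on the temperature, and rational slopes, at which pinning is the greatest threat, are included.

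We begin with the models.

\begin{definition}
A potential is a pair of convex functions $V_1,V_2:\Z\to\R\cup\{\infty\}$ that tend to $\infty$ at $\pm\infty$. The energy of an integer-valued function $h$ on a subgraph of $\Z^2$ is
$$H(h)=\sum_{e}V_i(\nabla_eh),\qquad \nabla_e h=h(\bo x+\bo e_i)-h(\bo x),$$
the sum being over its edges $e=(\bo x,\bo x+\bo e_i)$. The solid-on-solid (SOS) potential at inverse temperature $\beta>0$ with field $\bo p\in(-\beta,\beta)^2$ is $V_i(k)=\beta|k|-p_ik$.
\end{definition}
The discrete Gaussian model and integer Lipschitz functions are further examples.

\subsection{The cylinder and its free edge}

\begin{definition}
Let $\bo d$ be $(1,0)$ or $(1,1)$, and let $N\ge3$ and $L\ge1$ be integers. The cylinder is
$$\mc C=\{s\bo d+t\bo e_2: s\in\R,\ 0\le t\le L\}\big/\,\Z N\bo d,$$
equipped with the vertices and edges of $\Z^2$ that it contains. Its free edge is the circle $t=0$, which we parametrize by $s$.

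For $\alpha\in N^{-1}\Z$, a surface of slope $\alpha$ is an integer-valued function on the vertices with $0\le t\le L$ such that $h(\bo x+N\bo d)=h(\bo x)+\alpha N$. Its energy is summed over one period. We assume that some surface has finite energy, and write $P$ for the law proportional to $e^{-H}$ on surfaces modulo additive constants. The roughness of the edge is
$$R=\min_{\theta\in\R}\ \frac1N\sum_{s=1}^N\big(h(s\bo d)-\alpha s-\theta\big)^2 .$$
\end{definition}
No heights are prescribed on either boundary circle. By rotation invariance,
$$E(R)=\frac1{2N}\sum_{s=1}^N\Var\big(h(s\bo d)-h(\bo 0)\big).$$

\subsection{The surface tension and the crystal}

\begin{definition}
For the SOS potential, let $Z_\ell(\bo p)$ be the sum of $e^{-H}$ over functions on $\{1,\ldots,\ell\}^2$, modulo constants. Set
$$f(\bo p)=\lim_{\ell\to\infty}\ell^{-2}\log Z_\ell(\bo p),\qquad
\sigma(\bo u)=\sup_{\bo p\in(-\beta,\beta)^2}\big(\bo p\cdot\bo u-f(\bo p)\big).$$
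We call $\sigma$ the surface tension, and the graph of $-f$ the crystal. For $A\subseteq\R^2$, we write $\partial\sigma(A)$ for the set of subgradients of $\sigma$ at points of $A$.
\end{definition}
The limit exists by Lemma \ref{tile}. By the variational principle, $\sigma(\bo u)$ is the least specific free energy at slope $\bo u$, which is the definition in \cite{sheffield}. The graph of $-f$ is the top of the Wulff shape, in the form given by Andreev \cite{andreev}. The crystal has a facet over $\partial\sigma(\bo u)$ whenever this set has positive area. We write $\mc F=\partial\sigma(\bo 0)$, and $|\cdot|$ for area.

\subsection{Statement of results}

Let $\|\alpha\|$ denote the distance from $\alpha$ to $\Z$.

\begin{theorem}\label{edge}
There are absolute constants $c,C>0$ for which the following hold.
\begin{enumerate}
\item For any potential, either choice of $\bo d$ and any $L$, if $N\|\alpha\|\ge C$, then
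$$P\Big(R\le c\log\big(N\|\alpha\|\big)\Big)\le\exp\Big\{-\sqrt{N\|\alpha\|}\Big\}.$$
\item For any SOS potential, $\bo d=(1,1)$ and any $L$, if $|\alpha|\ge1$ and $N\ge C$, then
$$P\Big(R\le c(1+|\alpha|)^2\log N\Big)\le\exp\big\{-\sqrt N\big\}.$$
\end{enumerate}
\end{theorem}
In particular, the variance of height differences along the edge is at least logarithmic on average, with a constant that does not deteriorate as the temperature falls.

\begin{theorem}\label{curv}
For every $\beta>0$ and every Borel set $A\subseteq\R^2\setminus\{\bo 0\}$, the SOS surface tension satisfies
$$\big|\partial\sigma(A)\big|\le\int_A\frac{\pi^2}{(1+|u_1|+|u_2|)^4}\,d\bo u .$$
\end{theorem}
Where $\sigma$ is smooth, the left-hand side is $\int_A\det D^2\sigma$. At zero temperature, an SOS surface with $u_1,u_2>0$ is a uniform lozenge tiling. The entropy per lozenge has Hessian determinant $\pi^2$ as a function of two of the lozenge densities \cite{kos}. These densities are $u_i/(1+u_1+u_2)$, and the projective change of variables turns $\pi^2$ into the integrand above. The theorem thus says that, direction by direction, the crystal is at least as curved as it is at zero temperature.

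\begin{cor}\label{crystal}
For every $\beta>0$, the SOS crystal has the following properties.
\begin{enumerate}
\item The set $(-\beta,\beta)^2\setminus\mc F$ has area at most $2\pi^2/3$.
\item The function $\sigma$ is $C^1$ away from $\bo 0$, and $\mc F$ is a point or a strictly convex body.
\item If a disc of radius $r$ in $\mc F$ touches $\partial\mc F$ at $\bo p$, with outer unit normal $\bo n$, then, for all small $t>0$,
$$f(\bo p+t\bo n)-f(\bo p)\ge (72\pi)^{-1}r^{1/2}\,t^{3/2}.$$
\end{enumerate}
\end{cor}

\subsection{Related results and approaches}

Sheffield \cite{sheffield} proved that the surface tension of these models is strictly convex, and that ergodic gradient Gibbs measures of non-integer slope are rough. His argument gives no rate. Logarithmic lower bounds are known at high temperature, from Fr\"ohlich and Spencer \cite{fs} at zero slope, and from Ott and Schweiger \cite{os} with a tilt. For each slope with two non-zero components, Laslier and Lubetzky \cite{ll1,ll2} obtain a Gaussian free field limit for SOS and Ising interfaces at low enough temperature. In their regimes these works say much more than Theorem \ref{edge}, and they say it in the bulk. What Theorem \ref{edge} adds, at the edge, is the whole range of temperatures and potentials, with a universal constant.

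The zero-temperature crystal was found by Cerf and Kenyon \cite{ck}. The exponent $3/2$ is that of Pokrovsky and Talapov \cite{pt}, and a universal value of the Gaussian curvature at the rim of a facet was predicted in \cite{aay}. Theorem \ref{curv} and its corollary are one-sided forms of these predictions. Links between regularity of the surface tension at zero slope and delocalization appear in \cite{dkmo,dl}.

Our surgery is Sheffield's cluster swapping \cite{sheffield}. Comparing a state with its translate is an idea found there, and earlier in \cite{lsm,agl}. The count in Section \ref{secedge} is in the spirit of Burton and Keane \cite{bk}; a qualitative non-coexistence theorem in the half-plane is proved in \cite{kk}. Proposition \ref{exchange} is an inequality modelled on the Pl\"ucker identities of planar dimers, as in Kuo \cite{kuo}.

\subsection{Extensions}

We do not prove the conjectured logarithmic bound in the bulk. Our argument uses the fact that the vertices of the free edge lie on a single face; two disjoint clusters may alternate many times along an interior line. Nor do we treat the Ising interface, for which overhangs spoil Lemma \ref{dual}. Both problems are left open.

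\subsection{The structure of the paper}

Section \ref{sectools} collects the tools. Theorem \ref{edge} is proved in Section \ref{secedge}. The proof of Theorem \ref{curv} has two parts: an exact comparison with the Vandermonde determinant, in Section \ref{secex}, and its macroscopic limit, in Section \ref{seccurv}. Each of these three sections opens with an account of its idea.

\section{Notation and tools}\label{sectools}

Vectors are set in boldface. The constants $c$ and $C$ may vary from line to line. In Section \ref{secedge} they are absolute.

\subsection{Cluster swapping}

Let $g,g'$ be surfaces of the same slope. For an edge $e=(\bo x,\bo y)$ with $\bo y=\bo x+\bo e_i$, set
$$w_e=\exp\big\{-V_i(\nabla_eg)-V_i(\nabla_eg')\big\},$$
and let $\tilde w_e$ be the same expression after $g(\bo x)$ and $g'(\bo x)$ are interchanged. Given a set $\omega$ of edges, called open, assign to the triple $(g,g',\omega)$ the weight
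$$\prod_{e\in\omega}(w_e-\tilde w_e)_+\prod_{e\notin\omega}\min\{w_e,\tilde w_e\}.$$
The sum over $\omega$ is $e^{-H(g)-H(g')}$. A cluster is a connected component of $\omega$, possibly a single vertex. To swap a cluster is to interchange $g$ and $g'$ on it.

\begin{lemma}\label{swap}
Swapping a cluster preserves the weight. In a triple of positive weight, $g-g'$ is non-zero and of the same sign at the two ends of any open edge.
\end{lemma}
\head{Proof.} A swap fixes $w_e$ and $\tilde w_e$ unless exactly one end of $e$ is in the cluster. In that case $e$ is closed and the two numbers are interchanged. If the values of $g-g'$ at the ends of $e$ have non-positive product, then the two increments in $\tilde w_e$ lie between those in $w_e$ and have the same sum. Convexity gives $\tilde w_e\ge w_e$. \qed

We call a cluster positive if $g>g'$ on it.

\subsection{A planar duality}

\begin{definition}
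We distinguish two settings.
\begin{itemize}
\item In the vertical setting, the potential and $\bo d$ are arbitrary. We put $Th=h+1$ and $\bo v=\bo 0$. An edge is high for $(g,g')$ if $g>g'$ at both of its ends.
\item In the diagonal setting, the potential is SOS and $\bo d=(1,1)$. We put $Th=h(\cdot+\bo d)+1$ and $\bo v=\bo d/2$. An edge $(\bo x,\bo x+\bo e_i)$ is high for $(g,g')$ if $g>g'$ at both of its ends and also $g(\bo x)>g'(\bo x+\bo e_i)$.
\end{itemize}
Let $U(g,g')\subseteq\mc C$ be the union of the high edges and the vertices where $g>g'$.
\end{definition}
In either setting, $T$ preserves slope and energy.

\begin{lemma}\label{dual}
Every positive cluster of $(g,g',\omega)$, with its open edges, lies in $U(g,g')$. For any two surfaces $h,h'$ of the same slope,
$$U(h,h')\cap\big(U(Th',h)+\bo v\big)=\emptyset .$$
\end{lemma}
\head{Proof.} In the vertical setting, the first claim is Lemma \ref{swap}, and the second holds because no integer lies strictly between $h'(\bo x)$ and $h'(\bo x)+1$.

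Consider the diagonal setting. If $g>g'$ at $\bo x$ and at $\bo y=\bo x+\bo e_i$ but the edge is not high, then $g'(\bo x)<g(\bo x)\le g'(\bo y)<g(\bo y)$. All four increments in $w_e$ and $\tilde w_e$ are then non-negative. As $V_i$ is linear on the non-negative integers, $w_e=\tilde w_e$, and the edge is closed.

The set $U(Th',h)+\bo v$ lies on the dual lattice. The only shifted edge that meets $(\bo x,\bo x+\bo e_1)$ is the shift of $(\bo x-\bo e_2,\bo x)$. If the former is high for $(h,h')$, then $h(\bo x)>h'(\bo x+\bo e_1)$. If the latter is high for $(Th',h)$, then $h'(\bo x+\bo e_1)+1>h(\bo x)$. These cannot both hold. The other direction is symmetric. \qed

\subsection{Bounding partition functions by boxes}

\begin{lemma}\label{tile}
Let each edge of a box or cylinder carry a potential $\beta_e|k|-p_ek\ge c|k|$, and let $Z$ be the sum of $e^{-H}$ modulo constants.
\begin{enumerate}
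\item For disjoint square boxes $B_j$ in the graph, with free partition functions $Z(B_j)$, we have $Z\le C^r\prod_jZ(B_j)$. Here $C=C(c)$, and $r$ counts the boxes together with the vertices outside them.
\item The limit defining $f$ exists locally uniformly, and $f$ is convex and non-negative.
\item Suppose that the graph, scaled by $1/N$, converges to a fixed square or cylinder $\mc D$. Suppose that $\beta_e=\beta$ and that $p_e=p_i(\bo x/N)+o(1)$ uniformly over $e=(\bo x,\bo x+\bo e_i)$, for a continuous $\bo p:\mc D\to(-\beta,\beta)^2$. Then
$$\limsup N^{-2}\log Z\le\int_{\mc D}f(\bo p).$$
\end{enumerate}
\end{lemma}
\head{Proof.} Contract each box and choose a spanning tree. A surface is determined, modulo constants, by its increments in the boxes and on the tree. Discarding the energy of the other edges gives (1). Packing a large box with boxes of side $\ell$ now bounds the limit superior in the definition of $f$ by $\ell^{-2}\log(CZ_\ell)$, so the limit exists. Each $\log Z_\ell$ is convex and non-negative, whence (2). For (3), pack the graph with boxes of side $\ell$. The partition function of such a box is continuous in its finitely many fields. Let $N\to\infty$ and then $\ell\to\infty$. \qed

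\section{The free edge is logarithmically rough}\label{secedge}

Write $\varphi(s)=h(s\bo d)-\alpha s$ and $S_\theta=\sum_{s=1}^N(\varphi(s)-\theta)^2$. For $\lambda>0$, let $P_{\theta}$ be the law proportional to $\exp\{-H-\lambda S_\theta\}$ on surfaces, which are no longer taken modulo constants. Its partition function $Z(\lambda,\theta)$ has period one in $\theta$. Set
$$F(\lambda)=-\int_0^1\log Z(\lambda,\theta)\,d\theta,\qquad\text{so that}\quad F'\ge0,\quad -F''(\lambda)=\int_0^1\Var_\theta(S_\theta)\,d\theta .$$
For the first part of Theorem \ref{edge}, we use the vertical setting, with $\tau=1$ and $J=1/\|\alpha\|$. For the second, we may assume $\alpha\ge1$, by changing the signs of $h$ and $\bo p$. We then use the diagonal setting, with $\tau=1+\alpha$ and $J=1$. In both cases, $T$ maps $P_\theta$ to $P_{\theta+\tau}$.

\begin{prop}\label{heat}
If $2^{12}/N\le\lambda\tau^2\le1/J$, then $-F''(\lambda)\ge c\,\tau^2N/\lambda$.
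\end{prop}
The proposition says that each doubling of $\lambda$ removes a fixed amount of variance per site. Here is the reason. Take independent surfaces $h$ and $h'$, with $h$ centred part of the way from $h'$ to $Th'$. Clusters that barely touch the edge have almost unbiased signs, so they do not account for the mean of $h-h'$. If $F''$ is small, there are few clusters of intermediate size. The mean must then be carried by a few very large positive clusters, which between them visit most intervals of the edge. The same holds for $Th'-h$. But a few disjoint connected sets cannot alternate many times along a boundary circle.

\head{Proof of Proposition \ref{heat}.} Set $A=2^{11}$, $K=2^{18}$ and $\ell=\lceil A/(\lambda\tau^2)\rceil$, so that $16J\le\ell\le N$. Choose $\nu=\lfloor N/\ell\rfloor$ disjoint intervals $I$, each of $\ell$ consecutive sites of the edge. Note that
\begin{equation}\label{scales}
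\lambda\tau^2\ell\ge A,\qquad\lambda\tau^2N\le4A\nu .
\end{equation}

\head{Means and variances.} Let $\mu_s(\theta)=E_\theta\varphi(s)$. Shifting a surface vertically, and along $\bo d$, gives
\begin{equation}\label{cov}
\mu_s(\theta+1)=\mu_s(\theta)+1,\qquad\mu_s(\theta+\alpha)=\mu_{s+1}(\theta)+\alpha .
\end{equation}
Since the potential is convex, $P_\theta$ satisfies the FKG lattice condition, so all covariances of heights are non-negative. As $\mu_s'=2\lambda\sum_{s'}{\rm Cov}_\theta(\varphi(s),\varphi(s'))$,
\begin{equation}\label{var}
\int_0^1\Var_\theta\Big(\sum_{s\in I}\varphi(s)\Big)d\theta\le\frac1{2\lambda}\sum_{s\in I}\int_0^1\mu_s'=\frac\ell{2\lambda}.
\end{equation}
Moreover $\mu_0$ is increasing, so $\mu_0(\theta)-\theta$ has oscillation at most one. By (\ref{cov}), $|\mu_s-\mu_{s'}|\le1$ for all $s,s'$. If $\delta\in j\alpha+\Z$ for an integer $j$, a telescoping sum therefore gives
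\begin{equation}\label{mean}
\sum_{s\in I}\big(\mu_s(\theta+\delta)-\mu_s(\theta)\big)\ge\delta\ell-|j| .
\end{equation}

\head{The two pairs.} In the vertical setting, choose $a\in[1/3,2/3]\cap(j\alpha+\Z)$ with $1\le j\le J$. In the diagonal setting, put $a=\lfloor\tau/2\rfloor$. Let $\theta$ be uniform on $[0,1]$. Given $\theta$, let $h$ and $h'$ be independent, with laws $P_{\theta+a}$ and $P_\theta$. Equip each of the pairs $(h,h')$ and $(Th',h)$ with open edges, according to the weights of Section \ref{sectools}. Write $\mathbb E$ for expectation over all of this.

Let $(g,g')$ be either pair. Its two centres differ by $\delta=a$ or $\delta=\tau-a$. In each case $\tau/4\le\delta\le\tau$, and (\ref{mean}) applies with $|j|\le J$. For a cluster $\Gamma$, let $m_\Gamma(I)$ be the sum of $|g-g'|$ over its sites in $I$. Let $m_\Gamma$ be the same sum over the whole edge, and put $y_\Gamma=\lambda\delta m_\Gamma$.

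Let $\mc G$ be generated by $\theta$, the open edges of the pair, and the unordered pairs $\{g(\bo x),g'(\bo x)\}$. The sum of the two confining terms $S$ equals a $\mc G$-measurable quantity minus $\delta\sum_\Gamma\epsilon_\Gamma m_\Gamma$, where $\epsilon_\Gamma$ is the sign of $g-g'$ on $\Gamma$. By Lemma \ref{swap}, these signs are independent given $\mc G$, with means $\tanh y_\Gamma$. Conditioning does not increase the expected variance. Writing $\gamma=-\lambda^2F''(\lambda)$, we find that
\begin{equation}\label{sech}
\mathbb E\sum_\Gamma\frac{y_\Gamma^2}{\cosh^2y_\Gamma}\le2\gamma .
\end{equation}
By (\ref{cov}), the sum of $g-g'$ over the edge has $\mathbb E$-mean $\delta N$, that is,
\begin{equation}\label{total}
\mathbb E\sum_\Gamma y_\Gamma\tanh y_\Gamma=\lambda\delta^2N .
\end{equation}
Call $\Gamma$ heavy if $y_\Gamma\ge K$, and light otherwise. By (\ref{total}) and (\ref{scales}), the expected number of heavy clusters is at most $8A\nu/K=\nu/16$.

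\head{Most intervals meet a positive heavy cluster.} Consider
$$W_I=\mathbb E\Big(\sum_{s\in I}(g-g')(s\bo d)\,\Big|\,\mc G\Big)=\sum_\Gamma m_\Gamma(I)\tanh y_\Gamma .$$
Given $\theta$, its mean is at least $\delta\ell-J\ge3\delta\ell/4$. By (\ref{var}), its variance given $\theta$ is at most $\ell/\lambda$ on average. So $W_I\le\delta\ell/2$ has probability at most $16/(\lambda\delta^2\ell)\le256/A=1/8$.

Light clusters contribute at most $(\lambda\delta)^{-1}\sum_{\rm light}y_\Gamma^2$ to $\sum_IW_I$. By (\ref{sech}), the expected number of intervals to which they contribute more than $\delta\ell/2$ is at most
$$\frac{4\gamma\cosh^2K}{\lambda\delta^2\ell}\le\gamma\cosh^2K .$$
An interval that suffers neither mishap meets a heavy cluster. Given $\mc G$, a heavy cluster is positive with probability at least $1-e^{-2K}\ge7/8$. Hence the expected number of intervals that meet no positive heavy cluster is at most $\nu/4+\gamma\cosh^2K$.

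\head{Conclusion by planarity.} Take the positive heavy clusters of $(h,h')$, together with those of $(Th',h)$ shifted by $\bo v$. Let $B$ be their number, so that $\mathbb E B\le\nu/8$. By Lemma \ref{dual}, they are pairwise disjoint connected subsets of $\mc C$.

Walk once round the edge, recording the name of each of these sets whenever it is met. By the Jordan curve theorem, the resulting word has no subsequence $\Gamma\,\Gamma'\,\Gamma\,\Gamma'$ with $\Gamma\ne\Gamma'$. Such a word changes letter at most $2B$ times. Indeed, a change from $\Gamma$ to $\Gamma'$ is either the last appearance of $\Gamma$ or the first of $\Gamma'$. Each interval that meets a positive heavy cluster of both pairs accounts for a change of its own. Thus
$$\nu-2\big(\nu/4+\gamma\cosh^2K\big)\le2\,\mathbb EB\le\nu/4 .$$
So $\gamma\ge\nu/(8\cosh^2K)$, and (\ref{scales}) gives $\gamma\ge c\lambda\tau^2N$. \qed

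\head{Proof of Theorem \ref{edge}.} Let $n=N/J$, which we may take to be large, and fix $\lambda$ by $2\lambda\tau^2N=\sqrt n$. Integrating Proposition \ref{heat} down from $1/(\tau^2J)$, and using $F'\ge0$, gives $F'\ge c_1\tau^2N\log n$ on $[\lambda,2\lambda]$, with $c_1$ absolute. Hence
\begin{equation}\label{gain}
F(2\lambda)-F(\lambda)\ge\tfrac12c_1\sqrt n\log n .
\end{equation}
If $\bar\varphi$ is the average of $\varphi$, then $S_\theta=NR+N(\bar\varphi-\theta)^2$. Summing over the additive constant, we find that $Z(\lambda,\theta)$ is a fixed multiple of
$$E\Big(e^{-\lambda NR}\,\Theta_{\lambda N}(\bar\varphi-\theta)\Big),\qquad\Theta_x(y)=\sum_{k\in\Z}e^{-x(y+k)^2}.$$
We have $\Theta_x\le1+\sqrt{\pi/x}$ and $\Theta_{2x}\ge\max\{e^{-x/2},\sqrt{\pi/(2x)}-1\}$. It follows that $\max\Theta_x\le5e^{x/2}\min\Theta_{2x}$ for all $x>0$. Since $R\ge0$, (\ref{gain}) yields
$$E\,e^{-2\lambda NR}\le5e^{\lambda N/2}e^{F(\lambda)-F(2\lambda)}\le5\exp\Big\{\tfrac14\sqrt n-\tfrac12c_1\sqrt n\log n\Big\}.$$
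By Markov's inequality, $R\le\frac14c_1\tau^2\log n$ has probability at most $e^{-\sqrt n}$ once $n$ exceeds an absolute constant. \qed

\section{The exchange inequality}\label{secex}

From now on we work in the diagonal setting. For boundary values $\phi$, let $Z(\phi)$ be the sum of $e^{-H(h)}$ over surfaces with $h(s\bo d)=\phi(s)$ for all $s$. The other end of the cylinder remains free. We write $T\phi(s)=\phi(s+1)+1$.

For two dimer configurations, a path of disagreement that leaves the boundary must return to it, and exchanging the configurations along this path yields a Pl\"ucker identity. SOS level lines may overlap, so that a single line cannot be exchanged injectively. We achieve the same effect on the boundary by two swaps, one for $(Th',h)$ and one for $(h,h')$. A maximum principle then compares $Z$ with the Vandermonde determinant, for which the resulting inequality is an equality.

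\begin{prop}\label{exchange}
Let $\phi'\le\phi\le T\phi'$ have the same slope. Let $[l_1,r_1],\ldots,[l_q,r_q]$ be arcs of the edge with integer endpoints, in cyclic order, with at least one site between consecutive arcs. Suppose that $\phi>\phi'$ exactly on these arcs, and that $\phi=T\phi'$ on each $[l_j,r_j-1]$. Form $(\phi_j,\phi_j')$ by interchanging $\phi$ with $T\phi'$ on $[l_1,r_j-1]$, and then interchanging the new $\phi$ with the new $\phi'$ on $[l_1,r_j]$. Then
$$Z(\phi)Z(\phi')\le\sum_{j=1}^qZ(\phi_j)Z(\phi_j').$$
\end{prop}
\head{Proof.} Let $h,h'$ have boundary values $\phi,\phi'$. Let $\mc U$ be the union of $U(h,h')$ and the arcs, regarded as closed subsets of the boundary circle. Then $\mc U$ meets this circle only in the arcs, and $h>h'$ at all of its vertices. It is disjoint from $U(Th',h)+\bo v$, by Lemma \ref{dual} and because the latter set meets the circle only at points $s+1/2$ with $\phi(s)<T\phi'(s)$.

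Let $\Gamma$ be the component of $\mc U$ that contains the first arc, and let $j$ be the largest index of an arc in $\Gamma$. We show that the pairs with a given $j$ have total weight at most $Z(\phi_j)Z(\phi'_j)$. Put $l=l_1$ and $r=r_j$. The open boundary interval $(r,l+N)$ avoids $\Gamma$; let $O$ be the component of $\mc C\setminus\Gamma$ that contains it. Since $\Gamma$ joins $l$ to $r$, the Jordan curve theorem shows that $O$ contains no point of $[l,r]$.

\head{The first swap.} Equip $(Th',h)$ with open edges, and swap all clusters that meet $[l,r-1]$. Clusters on which $Th'=h$ are unaffected. The others are positive; call their union $G$. Each component of $G+\bo v$ avoids $\Gamma$ and contains a point of $(l,r)$. As $\overline O\subseteq O\cup\Gamma$,
\begin{equation}\label{away}
(G+\bo v)\cap\overline O=\emptyset .
\end{equation}
In particular, $G$ contains no boundary site outside $[l,r-1]$, so the swap performs the first interchange in the statement. Write the result as $(Tg',g)$. Note that $g(\bo x)=h(\bo x)$ unless $\bo x+\bo v\in G+\bo v$, and that $g'(\bo x)=h'(\bo x)$ unless $\bo x-\bo v\in G+\bo v$.

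\head{No high path is created.} We claim that no path of high edges for $(g,g')$ leads from a boundary site outside $[l,r]$ to one inside. Such a path would start in $O$, on an arc of index greater than $j$. Stop it at its first vertex outside $O$, which lies in $\Gamma$. The interiors of the edges traversed so far lie in $O$. We check that these edges were already high for $(h,h')$.

If $\bo x\in O$ is a vertex, then the open segments from $\bo x$ to $\bo x\pm\bo v$ avoid $\Gamma$, so $\bo x\pm\bo v\in\overline O$. By (\ref{away}), both heights at $\bo x$ are unchanged. At the final vertex, $h>h'$ because it lies in $\Gamma$. Thus $h>h'$ along the whole path. If $(\bo x,\bo x+\bo e_i)$ is an edge of the path, then $\bo x+\bo v$ and $\bo x+\bo e_i-\bo v$ are the centres of the two adjacent faces, and lie in $\overline O$. So $h(\bo x)=g(\bo x)>g'(\bo x+\bo e_i)=h'(\bo x+\bo e_i)$.

The path therefore lies in $\mc U$, and joins $\Gamma$ to an arc of index greater than $j$. This contradiction proves the claim.

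\head{The second swap.} The first swap is a weight-preserving involution of triples. So the pairs with index $j$ weigh no more than the set of pairs $(g,g')$ that have the once-interchanged boundary values and satisfy the claim. Equip each such pair with open edges, and swap all clusters that meet $[l,r]$. Since $g\ge g'$ at the other boundary sites, the claim and Lemmas \ref{swap} and \ref{dual} show that none of those sites is swapped. The result has boundary values $(\phi_j,\phi'_j)$. This map is also injective and weight-preserving. \qed

\begin{definition}\label{stair}
Fix integers $b\ge3$, $m\ge0$ and $1\le k<n$. Let $X\subseteq\Z/n\Z$ have $k$ elements, with indicator $X_j$, $j\in\Z$. Choose integer points $(s_j,z_j)$ with
$$s_{j+1}=s_j+b-X_j,\qquad z_{j+1}=z_j+m+X_j .$$
The staircase $\phi_X$ equals $z_{j+1}$ for $s_j<s\le s_{j+1}$. On the cylinder with $N=nb-k$ and slope $(nm+k)/N$, set $\psi(X)=Z(\phi_X)$. Also set
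$$\Delta(X)=\prod_{\{i,j\}\subseteq X}\big|e^{2\pi{\rm i}\,i/n}-e^{2\pi{\rm i}\,j/n}\big| .$$
\end{definition}
The number $\psi(X)$ is positive and does not depend on $(s_0,z_0)$. Both $\psi$ and $\Delta$ are invariant under rotation of $X$.

\begin{prop}\label{vdm}
If $I=\{1,\ldots,k\}$, then $\psi(X)/\psi(I)\le\Delta(X)/\Delta(I)$ for every $X$.
\end{prop}
\head{Proof.} Fix $\eta>1$, and let $X$ maximize $\psi/\Delta^\eta$. It suffices to show that $X$ is a cyclic interval, and then to let $\eta\downarrow1$. Suppose that $X$ has $q\ge2$ runs. Its rotation $Y=X+1$ is also a maximizer. The sets $X\setminus Y$ and $Y\setminus X$ have $q$ elements each, and they alternate round the circle.

Since $X_j-Y_j=X_j-X_{j-1}$, we may position the staircases $\phi=\phi_X$ and $\phi'=\phi_Y$ so that
$$(s_j,z_j)=(s_j',z_j')+X_{j-1}\,(-1,1).$$
The map $T$ moves these points by $(-1,1)$, and staircases are non-decreasing. It follows that $\phi$ and $\phi'$ satisfy the hypotheses of Proposition \ref{exchange}. The arcs are $[s_x+1,s_y+1]$, where $x\in X\setminus Y$ and $y$ is the next element of $Y\setminus X$.

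Fix $x\in X\setminus Y$, and let the first arc start at $s_x+1$. Suppose that the $j$th arc ends at $s_y+1$. The double interchange moves the points $(s_i,z_i)$ with $x<i\le y$ by $(1,-1)$, and the corresponding points $(s'_i,z'_i)$ by $(-1,1)$. It thus produces the staircases of
$$X^y=(X\setminus\{x\})\cup\{y\}\qquad\text{and}\qquad Y^y=(Y\setminus\{y\})\cup\{x\}.$$
Proposition \ref{exchange} and maximality give
\begin{equation}\label{max}
1\le\sum_{y\in Y\setminus X}\frac{\psi(X^y)\psi(Y^y)}{\psi(X)\psi(Y)}\le\sum_{y\in Y\setminus X}c_y^\eta,\qquad c_y=\frac{\Delta(X^y)\Delta(Y^y)}{\Delta(X)\Delta(Y)} .
\end{equation}
Identify $\Z/n\Z$ with the roots of unity. Points of $X\cap Y$ cancel from $c_y$, which is therefore the modulus of
\begin{equation}\label{cross}
\prod_{x'\in X\setminus Y,\ x'\ne x}\frac{y-x'}{x-x'}\ \prod_{y'\in Y\setminus X,\ y'\ne y}\frac{x-y'}{y-y'} .
\end{equation}
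By alternation, each of the two arcs between $x$ and $y$ holds equally many $x'$ and $y'$. Pairing them within each arc writes (\ref{cross}) as a product of positive cross-ratios. So (\ref{cross}) equals $c_y$.

Now interpolate the polynomial $\prod_{x'}(z-x')$, of degree $q-1$, at the $q$ points of $Y\setminus X$, and evaluate at $z=x$. Lagrange's formula reads $\sum_yc_y=1$. There are at least two terms, all positive, so $\sum_yc_y^\eta<1$. This contradicts (\ref{max}). \qed

\section{The curvature of the crystal}\label{seccurv}

\begin{prop}\label{visc}
Let $\bo u\ne\bo 0$, and let $Q$ be positive definite. If, for some $\bo p$ and all small $\bo z$,
$$\sigma(\bo u+\bo z)\ge\sigma(\bo u)+\bo p\cdot\bo z+\tfrac12\,\bo z\cdot Q\bo z,$$
then $\kappa:=\sqrt{\det Q}$ satisfies $\kappa\,(1+|u_1|+|u_2|)^2\le\pi$.
\end{prop}
The staircase of an evenly spread set is macroscopically straight, and that of an interval is a triangular wave. When $b$ is large, both slopes of this wave are close to the mean slope, so its cost is at least a Dirichlet energy with stiffness $\kappa$. Proposition \ref{vdm} bounds the same cost above by a logarithmic energy. The two energies are multiples of one Fourier series, and comparing them gives the constant.

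\head{Proof of Proposition \ref{visc}.} By reflection symmetry, assume that $u_1,u_2\ge0$, and put $\alpha=u_1+u_2>0$. By convexity, $\sigma(\bo u+\bo z)-\sigma(\bo u)-\bo p\cdot\bo z$ grows at least linearly outside a neighbourhood of $\bo 0$. Hence $\bo p\in(-\beta,\beta)^2$ and, for all small $\bo q$,
\begin{equation}\label{dualq}
f(\bo p+\bo q)\le f(\bo p)+\bo u\cdot\bo q+\tfrac12\,\bo q\cdot Q^{-1}\bo q .
\end{equation}
We use the SOS potential with field $\bo p$. In Definition \ref{stair}, take $b$ large and
$$m=\lfloor\alpha b-\alpha/2\rfloor,\qquad\rho=\frac{\alpha b-m}{1+\alpha},\qquad k=\lfloor\rho n\rfloor .$$
As $b$ varies, $\rho$ stays in a compact subset of $(0,1)$. The slope $\alpha_n=(nm+k)/N$ tends to $\alpha$ as $n\to\infty$. Take $L=MN$ for a fixed large integer $M$. Let $X$ be the evenly spread set, $X_j=\lfloor(j+1)k/n\rfloor-\lfloor jk/n\rfloor$.

\head{The determinants.} Hadamard's inequality gives $\Delta(X)\le k^{k/2}$. Moreover,
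$$n^{-2}\log\Delta(I)\to\int_0^\rho(\rho-t)\log(2\sin\pi t)\,dt=-\frac1{2\pi^2}\sum_{r\ge1}\frac{\sin^2\pi r\rho}{r^3},$$
by the series $\log(2\sin\pi t)=-\sum_{r\ge1}r^{-1}\cos2\pi rt$. Proposition \ref{vdm} implies that
\begin{equation}\label{upperratio}
\limsup_n\ n^{-2}\log\frac{\psi(X)}{\psi(I)}\le\frac1{2\pi^2}\sum_{r\ge1}\frac{\sin^2\pi r\rho}{r^3}.
\end{equation}

\head{The lower bound for the straight boundary.} We claim that
\begin{equation}\label{straight}
\log\psi(X)\ge MN^2f(\bo p)-o(N^2).
\end{equation}
Consider first the free measure on a box of side $\ell$. Let $\bo q$ be a continuous vector field on the unit square, and put $q_e=q_i(\bo x/\ell)$. By Lemma \ref{tile}(3) and (\ref{dualq}), for small $t$ of either sign,
$$\limsup_\ell\ \ell^{-2}\log E\exp\Big\{t\sum_eq_e\nabla_eh\Big\}\le t\int\bo q\cdot\bo u+O(t^2).$$
So $\ell^{-2}\sum_eq_e\nabla_eh\to\int\bo q\cdot\bo u$ in probability.

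Next, lower $\beta$ slightly on the edges outside the concentric box of side $(1-2\delta)\ell$, and apply Lemma \ref{tile}(1) with that one box. Since $f\ge0$, the partition function grows by a factor of at most $\exp\{C\delta\ell^2+o(\ell^2)\}$. Thus, with probability tending to one, the sum of $|\nabla_eh|$ over those edges is at most $C\delta\ell^2$. Using no box at all bounds the sum over all edges by $C\ell^2$.

The rescaled surface is therefore bounded in $BV$, and its gradient converges weakly to $\bo u$. Let $g$ be $h-\bo u\cdot\bo x$ minus its average. As $BV$ embeds compactly in $L^1$, we have $\sum|g|=o(\ell^3)$ in probability. Compare each boundary value of $g$ with its average along an inward segment of length $\delta\ell$. This bounds the sum of $|g|$ over the boundary by $C\delta\ell^2+o(\ell^2)$. So, for any $\epsilon>0$ and large $\ell$, the surfaces for which this sum is at most $\epsilon\ell^2$ weigh at least $Z_\ell(\bo p)/2$.

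Pack the cylinder, away from its edge, with disjoint boxes of side $\ell$, leaving $O(N\ell)$ vertices. The plane $\alpha_ns+u_2t$ has gradient tending to $\bo u$, and we may take $\phi_X$ to lie within a bounded distance of it. Round this plane at the leftover vertices. In each box, place one of the surfaces just found, shifted by an integer to fit the plane. The edges outside the boxes have total energy at most $C(\epsilon+1/\ell)MN^2+o(N^2)$. Letting $n\to\infty$, then $\ell\to\infty$, then $\epsilon\to0$ proves (\ref{straight}).

\head{The upper bound for the triangular wave.} Over its $j$th step, a staircase gains $(1+\alpha)(X_j-\rho)$ on the line of slope $\alpha$. With a suitable choice of origin, then, $\phi_I(s)=\alpha_ns+Nw(s/N)+o(N)$. Here $w$ is the triangular wave on $\R/\Z$ that rises by $a$ over an interval of length $\rho'$ and falls back over the rest, where
$$a=\frac{(1+\alpha)\rho(1-\rho)}{b-\rho},\qquad\rho'=\frac{\rho(b-1)}{b-\rho}.$$
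Its Fourier coefficients satisfy
$$|\hat w_r|=\frac{a\,|\sin\pi r\rho'|}{2\pi^2r^2\rho'(1-\rho')},\qquad r\ne0 .$$
Fix $r_0$. On the half-infinite cylinder of period $\bo d$, let $\zeta$ be the decaying solution of ${\rm div}(Q\nabla\zeta)=0$ whose boundary values consist of the modes $0<|r|\le r_0$ of $w$. An area-preserving linear map turns $Q$ into $\kappa$ times the identity, so
$$\mc E:=\int\nabla\zeta\cdot Q\nabla\zeta=4\pi\kappa\sum_{r=1}^{r_0}r|\hat w_r|^2 .$$
We have $Q\nabla\zeta=(\partial_2\chi,-\partial_1\chi)$ for a smooth, periodic, exponentially decaying function $\chi$. Cut $\chi$ off smoothly between $t=M-2$ and $t=M-1$, and let $\bo q=(\partial_2\chi,-\partial_1\chi)$ for the new $\chi$. Then $|\bo q|\le C(r_0,Q,\alpha)/b$, so (\ref{dualq}) applies when $b$ is large. As $M\to\infty$, we have $\int\bo q\cdot Q^{-1}\bo q\to\mc E$.

For an edge $e$, let $q_e$ be the value of $N\chi(\cdot/N)$ at the centre of the face on its left, minus the value on its right. This flow is divergence-free at every vertex off the edge of the cylinder. So $\sum_eq_e\nabla_eh$ is the same for all real-valued $h$ of slope $\alpha_n$ with boundary values $\phi_I$. Evaluating it on any extension that is macroscopically Lipschitz, and integrating by parts, gives
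$$\sum_eq_e\nabla_eh=N^2\Big(\int\bo q\cdot\bo u+\mc E\Big)+o(N^2).$$
The boundary term is $\mc E$ because the normal component of $\bo q$ there contains only the modes $0<|r|\le r_0$.

Multiply the weight of each surface by $\exp\{\sum_eq_e\nabla_eh\}$, and then release the boundary values. Lemma \ref{tile}(3) and (\ref{dualq}) give
\begin{align}
N^{-2}\log\psi(I)&\le\int\big(f(\bo p+\bo q)-\bo q\cdot\bo u\big)-\mc E+o(1)\nonumber\\
&\le Mf(\bo p)+\frac12\int\bo q\cdot Q^{-1}\bo q-\mc E+o(1).\label{wave}
\end{align}

\head{Comparing the three estimates.} Combine (\ref{upperratio}), (\ref{straight}) and (\ref{wave}), use $N/n\to b-\rho$, and let $M\to\infty$. The quantity $(b-\rho)^2\mc E/2$ is at most the right-hand side of (\ref{upperratio}). That is,
$$\frac{\kappa(1+\alpha)^2}{\pi}\Big(\frac{\rho(1-\rho)}{\rho'(1-\rho')}\Big)^2\sum_{r=1}^{r_0}\frac{\sin^2\pi r\rho'}{r^3}\le\sum_{r\ge1}\frac{\sin^2\pi r\rho}{r^3}.$$
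Let $b\to\infty$ along a subsequence on which $\rho$, and so also $\rho'$, converges to a point of $(0,1)$. Then let $r_0\to\infty$. We obtain $\kappa(1+\alpha)^2\le\pi$. \qed

\head{Proof of Theorem \ref{curv}.} This is the standard passage from a viscosity inequality to one for measures. The map $A\mapsto|\partial\sigma(A)|$ is a finite Borel measure, so we may assume that $A$ is compact. Let
$$\sigma_\epsilon(\bo y)=\min_{\bo u}\big\{\sigma(\bo u)+|\bo y-\bo u|^2/(2\epsilon)\big\},$$
with minimizer $\bo u(\bo y)$. The function $\sigma_\epsilon$ is convex with Lipschitz gradient, and $|\bo y-\bo u(\bo y)|\le2\beta\epsilon$. If $\bo p\in\partial\sigma(\bo u)$, then $\bo y=\bo u+\epsilon\bo p$ satisfies $\bo u(\bo y)=\bo u$ and $\nabla\sigma_\epsilon(\bo y)=\bo p$. The area formula therefore gives
$$|\partial\sigma(A)|\le\int_{\{\bo y:\,\bo u(\bo y)\in A\}}\det D^2\sigma_\epsilon .$$
For all $\bo z$, we have $\sigma(\bo u(\bo y)+\bo z)-\sigma(\bo u(\bo y))\ge\sigma_\epsilon(\bo y+\bo z)-\sigma_\epsilon(\bo y)$. Wherever the integrand is defined and positive, Proposition \ref{visc} thus applies at $\bo u(\bo y)$ with $Q=(1-\delta)D^2\sigma_\epsilon(\bo y)$, for any $\delta\in(0,1)$. The integrand is at most $\pi^2(1+|u_1(\bo y)|+|u_2(\bo y)|)^{-4}$. Let $\epsilon\to0$. \qed

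\head{Proof of Corollary \ref{crystal}.} Every point of $(-\beta,\beta)^2$ is a subgradient of $\sigma$. The integrand in Theorem \ref{curv} has integral $\pi^2/6$ over each quadrant. This proves (1).

For the rest, we use Sheffield's theorem \cite{sheffield} that $\sigma$ is strictly convex on $\R^2$. It implies that every $\partial\sigma(\bo u)$ lies in the open square, and that $f$ is $C^1$ there.

Let $g\ge0$ be $f$ minus one of its tangent planes. Let $\mc R$ be a rectangle in the open square, with sides $a_1,a_2$, whose interior avoids $\mc F$. Put $G=\max_{\mc R}g$. On the concentric rectangle with sides $a_i/3$, the derivatives of $g$ along the sides are at most $3G/a_i$ in modulus, by convexity. The image of this smaller rectangle under $\nabla f$ avoids $\bo 0$ and has area at most $36G^2/|\mc R|$. Theorem \ref{curv} gives $|\mc R|/9\le36\pi^2G^2/|\mc R|$, that is,
\begin{equation}\label{rect}
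\max_{\mc R}g\ge|\mc R|/(18\pi).
\end{equation}

Suppose that a segment lies in $\partial\sigma(\bo u)$ for some $\bo u\ne\bo 0$, or in the boundary of $\mc F$. Take $g$ to vanish on it, and erect on it a rectangle of small width $t$ whose interior avoids $\mc F$. Since $\nabla g$ is continuous and zero on the segment, $\max_{\mc R}g=o(t)$. This contradicts (\ref{rect}), and (2) follows.

For (3), use coordinates centred at $\bo p$ with second axis $\bo n$, and take $g=f-f(\bo p)$. For $t\le r$, the points $(\pm\sqrt{rt},-t)$ lie in the disc, where $g=0$. The triangle that they form with $(0,t)$ contains the rectangle $[-\sqrt{rt}/4,\sqrt{rt}/4]\times[0,t/2]$, whose interior avoids $\mc F$. Convexity and (\ref{rect}) give $g(0,t)\ge t\sqrt{rt}/(72\pi)$. \qed

\end{document}
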